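\documentclass{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}{Remark}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\Nd}{\mathsf N}
\title{A bipartite graph with a transcendental Tur\'an exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \textit{Tur\'an number} $\ex(n,H)$ is the largest number of edges in an $n$-vertex graph containing no copy of $H$. Erd\H os and Simonovits conjectured that for every bipartite graph $H$ it has the order of a rational power of $n$. We disprove this conjecture: there is a single bipartite graph $H$ with $\ex(n,H)=n^{\alpha+o(1)}$, where $\alpha$ is transcendental. The main step is to recover a finite field from an arbitrary $H$-free graph with too many edges. The exponent is then determined by the growth rate of tri-colored sum-free sets.
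\end{abstract}

\section{Introduction}

For a graph $H$, the \textit{Tur\'an number} $\ex(n,H)$ is the largest number of edges in an $H$-free graph of order $n$. Its asymptotics are given by the Erd\H os--Stone--Simonovits theorem unless $H$ is bipartite. For bipartite graphs, much of the theory has been guided by the following conjecture (see \cite{Er,FS}).

\begin{conjecture}[Erd\H os and Simonovits]\label{conj}
For every bipartite graph $H$ with at least two edges, there is a rational number $\alpha$ such that $\ex(n,H)=\Theta(n^\alpha)$.
\end{conjecture}

Erd\H os and Simonovits also asked the converse question, whether every rational in $[1,2]$ is an exponent. Bukh and Conlon \cite{BC} proved this for finite forbidden families. A proof for single graphs, found by an AI system, was recently reported by Adamczewski and Bloom \cite{AB} and explained by Conlon et al.\ \cite{CJ}. Conjecture~\ref{conj} is not settled by these works.

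If one counts triangles instead of edges, the analogous statement fails. Using the work of Ruzsa and Szemer\'edi \cite{RS}, Alon and Shikhelman \cite{AS} showed that $n^{2-o(1)}\le\ex(n,K_3,H)=o(n^2)$ when $H$ is a book. Gao, Wu and Xue \cite{GWX} determined all generalized theta graphs with this behavior, and contrasted it with the behavior conjectured for $\ex(n,H)$. In these examples the exponent is still an integer, and only a factor $n^{o(1)}$ is lost.

We show that for ordinary Tur\'an numbers even the exponent need not be rational. For a prime $p$, define $\gamma_p$ by
\[
p^{\gamma_p}=\min_{t>0}\ t^{-(p-1)/3}(1+t+\dots+t^{p-1}).
\]

\begin{theorem}\label{thm:main}
Let $r$ be a sufficiently large prime, and let $p\equiv1\pmod3$ be a prime that is sufficiently large in terms of $r$. Put
\[
\beta=2-\frac2r-\frac{2-\gamma_p}{r^2},\qquad \alpha=2-\frac1\beta .
\]
Then $\alpha$ is transcendental, and there is a bipartite graph $H$ such that
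\[
n^{\alpha-o(1)}\le \ex(n,H)=O(n^\alpha).
\]
\end{theorem}

\begin{remark}
Thus Conjecture~\ref{conj} is false even with $\Theta(n^\alpha)$ weakened to $n^{\alpha+o(1)}$. As $r$ grows, the exponents tend to $3/2$ from below, so there are infinitely many of them.
\end{remark}

The lower bound comes from incidence graphs of point sets which encode a tri-colored sum-free set (Section~\ref{sec:models}). In a projective plane, chains of perspectivities preserve cross-ratios, so they can serve as the wires of an arithmetic circuit. The graph $H$ joins many unsatisfiable circuits by switches, at least one of which must be on (Section~\ref{sec:H}). A circuit that is switched off can be embedded in every sufficiently dense graph. Hence a dense $H$-free graph cannot satisfy even one of the circuits (Section~\ref{sec:embed} and Lemma~\ref{lem:chart}). This lets us give its vertices coordinates in a finite field (Section~\ref{sec:field}).

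Several ideas come from earlier work. Random polynomials were used for Tur\'an problems by Bukh \cite{Bu}. Our linking lemma is in the spirit of results of Janzer \cite{Ja} and Tomon \cite{To}, and the division into large and small codegrees is familiar from work of Conlon, Janzer and Lee \cite{CJL}. The construction of the field adapts Ruzsa calculus and the sum-product argument of Bourgain, Katz and Tao \cite{BKT}, as presented in \cite[Chapter 2]{TV}. Gowers and Long \cite{GL} studied the related problem of recovering a group from a partial multiplication table.

\section{Definitions and some auxiliary results}

\textbf{Notation.} A \textit{$t$-star} is a tuple $S=(u;x_1,\dots,x_t)$ of distinct vertices with $x_i\in N(u)$. For $I\subseteq[t]$, the substar with leaves indexed by $I$, in increasing order, is $S_I$. Two disjoint $t$-stars $(u;x_1,\dots,x_t)$ and $(v;x'_1,\dots,x'_t)$ form a \textit{step} if every $x_ix'_i$ is an edge. These edges are its \textit{strands}. The \textit{cross-ratio} of four distinct points of a projective line is the image of the fourth under the projectivity sending the first three to $\infty,0,1$.

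For a field $k$, call $T\subseteq k^2$ \textit{sum-free} if, for $t,t',t''\in T$, the equation $t_1+t'_2=t''_1+t''_2$ implies $t=t'=t''$. Equivalently, the triples $(t_1,t_2,-t_1-t_2)$ form a tri-colored sum-free set.

\begin{theorem}[Blasiak et al.\ \cite{BCC}; Kleinberg, Sawin and Speyer \cite{KSS}, Norin \cite{No}, Pebody \cite{Pe}]\label{thm:sumfree}
Fix a prime $p$ and let $Q$ be a power of $p$. The largest sum-free subset of $\mathbb F_Q^2$ has size at most $3Q^{\gamma_p}$ and at least $Q^{\gamma_p-o(1)}$.
\end{theorem}

\begin{theorem}[Vinh \cite{Vi}]\label{thm:vinh}
A set $P$ of points and a set $\cL$ of lines in $\mathbb F_q^2$ have at most $|P||\cL|/q+\sqrt{q|P||\cL|}$ incidences.
\end{theorem}

\begin{theorem}[Sudakov, Szemer\'edi and Vu \cite{SSV}; see also {\cite[Section 6.4]{TV}}]\label{thm:paths}
Let $\kappa\le1/2$. If a bipartite graph has parts of size at most $n$ and at least $\kappa n^2$ edges, then its parts contain sets $U,V$ of size at least $\kappa^{O(1)}n$ such that every pair in $U\times V$ is joined by at least $\kappa^{O(1)}n^2$ walks of length three.
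\end{theorem}

\begin{theorem}[Lang and Weil \cite{LW}]\label{thm:LW}
If $k$ is an infinite ultraproduct of finite fields, then the $k$-points of an absolutely irreducible variety over $k$ are Zariski dense.
\end{theorem}

\noindent\textbf{Dimension.} We use Hrushovski's coarse dimension \cite{Hr}; a self-contained account is in \cite[Section 2]{BB}. Take an ultrapower of the hereditarily finite sets by a nonprincipal ultrafilter on $\mathbb N$. Its objects, which are represented by sequences of finite objects, are called \textit{internal}. Theorems about finite sets hold for internal sets, with nonstandard cardinalities. Constants in $O(\cdot)$ are always standard, and ``finite'' has its usual meaning.

Fix an infinite integer $d$. For an internal set $X$, let $\delta(X)$ be the standard part of $\log_d|X|$. For a tuple $a$ and a countable set $C$ of internal parameters, $\delta(a/C)$ is the infimum of $\delta(X)$ over sets $X\ni a$ definable from $C$ and $d$. A \textit{copy} of $a$ over $C$ is a tuple lying in all these sets, that is, one with the same type. We write $I(a;b/C)=\delta(a/C)-\delta(a/bC)$, and say that $a,b$ are \textit{independent} over $C$ if this is zero. The following facts are standard.
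\begin{itemize}
\item Dimensions depend only on types, and $\delta(ab/C)=\delta(a/bC)+\delta(b/C)$. Hence $\delta$ and $I$ obey the basic rules for entropy and mutual information.
\item A $C$-definable set $X$ has a \textit{generic} element, one with $\delta(a/C)=\delta(X)$. Every tuple has a copy over $C$ which is independent over $C$ of any prescribed countable set. An \textit{independent copy} is always taken independent of everything chosen so far.
\item There is an internal set of copies of $a$ over $C$ of dimension $\delta(a/C)$, and none of larger dimension. (Existence follows from countable saturation.)
\end{itemize}

\section{Point sets with a transcendental exponent}\label{sec:models}

\begin{lemma}\label{lem:trans}
For primes $p\equiv1\pmod3$, the number $\gamma_p$ is transcendental, lies in $(0,1)$, and tends to $1$ with $p$.
\end{lemma}

\begin{proof}
Let $s=(p-1)/3$ and $\Phi(t)=\sum_{i=-s}^{2s}t^i$. Since $t^i+t^{-i}\ge2$ and $\Phi'(1)>0$, we have $2s+1\le\min\Phi<p$. This proves the last two assertions. The minimizer $t\ne1$ is a root of $\sum_{i=-s}^{2s}it^i$, so it is algebraic, and it is a unit for a valuation $\nu$ with $\nu(p)=1$. Logarithmic differentiation gives
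\[
\Phi(t)=t^{-s}\,\frac{t^p-1}{t-1}=\frac{p\,t^{-s}}{1-2s(t-1)}.
\]
If $\nu(t-1)>0$, the second expression has valuation $1$. Otherwise the first has valuation $0$, as $t^p-1\equiv(t-1)^p$ modulo $p$. A rational $\gamma_p$ would equal $\nu(\Phi(t))$, so $\gamma_p$ is irrational. Since $p^{\gamma_p}$ is algebraic, the Gelfond--Schneider theorem finishes the proof.
\end{proof}

Fix a large prime $r$, let $m=r^2$, and fix $p\equiv1\pmod3$ such that $\gamma=\gamma_p$ satisfies $1-\gamma<1/(m(m+1))$. Define $\eps>0$ by
\[
1/(\alpha-1)=2+\eps .
\]
Then $\eps=O(1/r)$, so we may assume that $\eps$ is smaller than any given absolute constant.

For a large prime $s$, put $Q=p^s$ and $q=Q^m$. Let $k\subset E\subset F$ be the fields of orders $Q$, $Q^r$ and $q$. There is no other field between $k$ and $F$. Let $\theta$ have degree $m$ over $\mathbb F_p$, and identify $F$ with $k^m$ using the basis $1,\theta,\dots,\theta^{m-1}$. Take a largest sum-free set $T\subseteq k^2$, and let
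\[
\Sigma=T\times k^{m-2r-1}\times\{0\}^{2r-1}\subseteq F .
\]
The \textit{ratio} of a vector $(x,z)\in F^2$ with $z\neq0$ is $x/z$.

\begin{lemma}\label{lem:X}
There is a constant $D$ such that, for all large $s$, some nonconstant $f\in F[x]$ of degree at most $D$ has the following properties. The set $X=f^{-1}(\Sigma\setminus\{0,1\})$ has size $\Theta(|\Sigma|)$, and
\begin{enumerate}
\item[\rm(1)] for all $a_1,\dots,a_r\in F^2$, at most $D$ vectors $b$ make the ratios of $a_1+b,\dots,a_r+b$ distinct elements of $X$;
\item[\rm(2)] every M\"obius image of $E\cup\{\infty\}$ contains at most $D$ elements of $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $t$ be a large constant and let $f$ be a uniformly random polynomial of degree less than $rt$. The events $f(x)\in\Sigma$ are $rt$-wise independent and have probability $\rho\le3Q^{\gamma-1}q^{-2/r}$. The size of $X$ follows from Chebyshev's inequality, and (2) from $q^3(2q^{1/r}\rho)^t=o(1)$.

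Suppose that (1) fails, with $D$ large in terms of $t$. Pass to many vectors $b$ on which each of the $r$ ratios is constant or injective. At most one is constant, since nonparallel lines meet only once. Now greedily choose $t$ of these vectors so that all values of the nonconstant ratios are distinct. The expected number of such configurations is at most $q^{2r+2t}\rho^{rt}$ if no ratio is constant. If one is constant, the vectors lie on a line through some $-a_i$, and the expected number is at most $rq^{2r+1+t}\rho^{(r-1)t}$. Both are $o(1)$ for large $t$.
\end{proof}

Let $h=f(f-1)$, let $W$ be the kernel of the trace from $F$ to $k$, and put
\[
\cP=\{(x,y): x\in X,\ y\in h(x)W\}.
\]
Then $|\cP|=q^{\beta+o(1)}$. Join $(x,y)$ in one copy of $\cP$ to $(x',y')$ in another if $y+y'=xx'+c$, where $c\in F$ is chosen to give at least $|\cP|^2/q$ edges. Either side can be regarded as the point set $\cP$, with the other side a set of lines.

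\begin{definition}
For each large prime $s$, fix one such structure and call it a \textit{model}. A \textit{limit model} is an infinite ultraproduct of models, over any index set.
\end{definition}

We keep the same notation in limit models. The next lemma says that a finite plane cannot contain a larger set which locally looks like $\cP$. The inclusion $K\subseteq F$ is not assumed to respect any internal structure.

\begin{lemma}\label{lem:rigid}
Let $K$ be an internal field of infinite order $q$, and let $P$ be an internal subset of the projective plane over $K$. Suppose that $K$ is a subfield of the field $F$ of a limit model, and that $gP\subseteq\cP$ for some $g\in \mathrm{PGL}_3(F)$. Then $|P|=O(q^\beta)$.
\end{lemma}

\begin{proof}
Assume that $|P|/q^\beta$ is infinite. We use the following observation twice. Let $Z\subseteq K^t$ consist of the nonzero vectors representing an infinite internal set of projective points. If $|Z|^r/q^{t(r-1)}$ is infinite, then there are $a_1,\dots,a_r$ such that, for infinitely many $b$, the vectors $a_i+b$ are pairwise nonproportional elements of $Z$. This follows by averaging over the classes of $r$-tuples under translation.

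\begin{claim}
The point $o=g^{-1}(0:1:0)$ is defined over $K$.
\end{claim}

\begin{proof}
Since $r(2-\beta)<3$, the observation applies to $P$. Apply $g$ to the resulting vectors and forget the second coordinate. By Lemma~\ref{lem:X}(1), either two of the vectors $b$ have the same image, or two of the ratios agree for some $b$. In the first case their difference represents $o$. In the second, $o$ lies on a line through two points of $P$. Delete this line from $P$ and repeat. Either the first case occurs, or $o$ lies on two distinct lines over $K$.
\end{proof}

Change coordinates over $K$ so that $o=(0:1:0)$, and discard the points at infinity. Then
\[
g(x,y)=\Big(\mu(x),\ \frac{e_0y+e_1x+e_2}{c_1x+c_2}\Big),\qquad \mu(x)=\frac{c_3x+c_4}{c_1x+c_2}.
\]
Let $X'$ be the set of first coordinates of $P$, and let $Y_x\subseteq K$ be the fiber over $x$. As $\mu(X')\subseteq X$, the observation and Lemma~\ref{lem:X}(1) give $|X'|=O(q^{1-2/r})$. Discarding $O(q^\beta)$ points, we may thus assume that $|Y_x|\ge q^{1-(2-\gamma)/m}$ for all $x\in X'$. Note that $|X'|\ge|P|/q\ge q^{1/2}$.

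\begin{claim}\label{cl:subfield}
The field $K_0=K\cap k$ is internal and has order $q^{1/m}$, and $|Y_x|\le q^{1-1/m}$ for all $x\in X'$. Moreover, there is $e\in F^*$ such that
\[
R(x)=e(c_1x+c_2)h(\mu(x))
\]
belongs to $K^*k^*$ for every $x\in X'$.
\end{claim}

\begin{proof}
By Lemma~\ref{lem:X}(2) there is $\vartheta\in K\setminus E$. It has degree $m$ over $k$. Hence every internal subset of $K\cap k$ has at most $q^{1/m}$ elements. Let
\[
A_x=\{\lambda\in K:\ \lambda\vartheta^i\in Y_x-Y_x\text{ for }0\le i\le m-2\}.
\]
Averaging $Y_x^{m-1}$ over the lines in direction $(1,\vartheta,\dots,\vartheta^{m-2})$ gives
\[
|A_x|\ge q(|Y_x|/q)^{m-1}\ge q^{1/m-(1-\gamma)}>q^{1/(m+1)}.
\]
The elements $\lambda\in F$ with $\lambda\vartheta^i\in W$ for $0\le i\le m-2$ form a one-dimensional $k$-space. So $A_x\subseteq R(x)k$ for a suitable $e$ independent of $x$, which proves the last assertion. Dividing $A_x$ by a nonzero member gives an internal set $A\subseteq K\cap k$. Thus $|A_x|\le q^{1/m}$, and the bound on $|Y_x|$ follows.

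For $\lambda\in K_0$ we have $|A+\lambda A|\le q^{1/m}<|A|^2$, so $\lambda\in(A-A)/(A-A)$. Hence $K_0=(A-A)/(A-A)$ is internal. Its order lies in $(q^{1/(m+1)},q^{1/m}]$, so $[K:K_0]=m$.
\end{proof}

In particular $K$ contains $\mathbb F_{p^m}$, and our identification of $F$ with $k^m$ identifies $K$ with $K_0^m$. Since $s$ runs through primes, $k$ contains no finite field other than $\mathbb F_p$. The unique extension of $K_0$ of degree $j$ is therefore $K_0\mathbb F_{p^j}$, and so $K_0$ is algebraically closed in $k$.

\begin{claim}
The rational function $\phi=f\circ\mu$ is defined over $K$.
\end{claim}

\begin{proof}
List the $k$-coordinates of $e,c_1,\dots,c_4$ and of the coefficients of $f$ in a tuple $\zeta$. Let $V$ be the smallest variety over $K_0$ containing $\zeta$. As $K_0$ is perfect and algebraically closed in $k$, it is absolutely irreducible. Let $V^\circ$ be the open part on which $e$, the determinant of $\mu$ and the leading coefficient of $f$ have nonzero norm. Each $\zeta'\in V^\circ(k)$ defines functions $\phi'$ and $R'$.

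For $x\in X'$, choose $\lambda_x\in K^*$ with $R(x)/\lambda_x\in k$. After multiplying by the norm of the denominator, this condition is a system of polynomial equations in $\zeta$ over $K_0$. It therefore holds for $\zeta'$ too. Thus $\psi=R'/R$ takes values in $k$ on all but finitely many elements of $X'$.

Suppose that $\psi$ is nonconstant. Then $\psi(x)\in k$ confines $x\in k^m$ to an algebraic set of dimension at most one. Indeed, in the linear coordinates given by the $m$ conjugates of $x$, it reads $\psi^{(1)}(x^{(1)})=\dots=\psi^{(m)}(x^{(m)})$. The Zariski closure of $X'\subseteq K_0^m$ is defined over $K_0$, so $|X'|=O(|K_0|)$, a contradiction.

Hence $R'$ is a constant multiple of $R$. Every finite point at which $\phi'$ equals $0$, $1$ or $\infty$ is a zero or pole of $R'$, and so of $R$. A nonconstant rational function is determined by its divisor and one point where it equals $1$. Thus there are finitely many possibilities for $\phi'$, each given by a closed condition on $\zeta'$. By Theorem~\ref{thm:LW} and irreducibility, $\phi'=\phi$ throughout $V^\circ(k)$. By the same theorem, $V^\circ$ has a $K_0$-point.
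\end{proof}

Now $\phi(X')$ is an internal subset of $\Sigma\cap K_0^m$. Its projection to the first two coordinates is sum-free, so Theorem~\ref{thm:sumfree} gives $|X'|=O(|K_0|^{\gamma+m-2r-1})$. By Claim~\ref{cl:subfield}, $|P|\le|X'|q^{1-1/m}=O(q^\beta)$, a contradiction.
\end{proof}

\section{The forbidden graph}\label{sec:H}

Let $L=12\cdot3^{\lceil C_1/\eps\rceil}$, where $C_1$ is a large absolute constant. We define a graph $H_N$ for every positive integer $N$.

\begin{definition}
The \textit{core} consists of the following parts.
\begin{itemize}
\item The \textit{frame} is a step $(u;x_1,x_2,x_3)$, $(v;x'_1,x'_2,x'_3)$.
\item The \textit{skeleton} has a root, $N$ \textit{tips}, and $3N$ internally disjoint paths of length $L+1$, three from the root to each tip. Every vertex of these paths other than a tip has its own new neighbor, its \textit{pendant}. The pendant is joined to $u$ if the vertex is at even distance from the root, and to $v$ otherwise. Pendants have color $6$.
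\item There are $N$ further neighbors of $u$ of each color $4,5,6$, and two uncolored neighbors $z,z'$ of $u$.
\end{itemize}
\end{definition}

If $x$ is $z$, $z'$ or a colored neighbor of $u$, its \textit{port} is the star $(u;x_1,x_2,x_3,x)$. For a pendant $y$ at $v$, add a new $4$-star forming a step with $(v;x'_1,x'_2,x'_3,y)$, and call it the port of $y$.

A \textit{wire} is a set of $4$-stars. At the end of the construction, any two stars in the same wire are joined by a sequence of $L$ steps through new vertices. Each port starts its own wire.

Consider a copy of such a configuration in the incidence graph of a plane over a field. The leaves of a $4$-star are collinear points or concurrent lines, so they have a cross-ratio. The two centers of a step are not incident, since there is no $4$-cycle. Hence a step is a perspectivity, and all stars in a wire have the same cross-ratio. This is the \textit{value} of the wire; an empty wire is given an arbitrary value. The value of a vertex with a port is the value of its wire. Distinct neighbors of $u$ have distinct values.

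To add a \textit{node} $\Nd(a,b,s,t)$ on four wires, take three new $5$-stars with leaves indexed by $12345$, $12346$ and $12456$. Put their substars indexed by $1234$, $1235$, $1236$, $1456$ into $a,b,s,t$, respectively. Put those indexed by $1245$ into one new wire, and those indexed by $1246$ into another. In a plane the new wires have values $b/a$ and $s/a$, and the third star then gives
\begin{equation}\label{eq:node}
a\ne b,\qquad t=\frac{s-a}{b-a}.
\end{equation}

A \textit{switch} between wires $a,a'$, controlled by wires $s,s'$, consists of four new wires $b,b',t,t'$ and the nodes
\[
\Nd(a,b,s,t),\quad \Nd(a,b,s',t'),\quad \Nd(a',b',s,t),\quad \Nd(a',b',s',t').
\]
An affine function is determined by its values at two points. So in a plane, $s\neq s'$ implies $a=a'$.

\begin{definition}
A \textit{test} consists of at most $N$ variables of each color $4,5,6,0$, a set of quadruples $(a,b,s,t)$ of variables with these respective colors, and a color-preserving assignment of some colored core vertices to variables. It is \textit{satisfiable} if there are a copy of the core in a model and values for the variables such that every quadruple satisfies \eqref{eq:node} and every assigned vertex has the value of its variable.
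\end{definition}

Here the value of a pendant $y$ at $v$ is the cross-ratio of $x'_1,x'_2,x'_3,y$. List the unsatisfiable tests, up to renaming variables, as $T_1,\dots,T_g$. Take wires $z_0,\dots,z_g$, where $z_0$ is the wire of $z$ and $z_g$ is that of $z'$. For each $T_j$, add a new wire for each variable and a node for each quadruple. Between the wire of each assigned vertex and that of its variable, add a switch controlled by $z_{j-1},z_j$. The resulting graph is $H_N$. It is bipartite, with the centers of all stars in wires on the side of $u$.

\begin{lemma}\label{lem:lower}
For every $N$, we have $\ex(n,H_N)\ge n^{\alpha-o(1)}$.
\end{lemma}

\begin{proof}
In a copy of $H_N$ in a model, $z_0$ and $z_g$ have different values. Hence so do $z_{j-1}$ and $z_j$ for some $j$, and then $T_j$ is satisfiable. So every model is $H_N$-free. A model has $q^{\beta+o(1)}$ vertices and at least $q^{2\beta-1-o(1)}$ edges. The ratio of consecutive primes tends to $1$, so adding isolated vertices gives the bound for all $n$.
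\end{proof}

\section{Embedding lemmas}\label{sec:embed}

From now on, suppose for a contradiction that $\ex(n,H_N)/n^\alpha$ is unbounded for every $N$.

Fix $N$ and take a bipartite $H_N$-free graph for which this ratio is very large. Passing to a subgraph, we may assume that it has $n$ vertices and $\omega n^\alpha$ edges, that every set $U$ spans at most $\omega|U|^\alpha$ edges, and that $\omega$ is as large as we wish. For a small constant $\kappa$, any $\kappa n$ vertices meet at most $(1+1/\kappa)\omega(2\kappa n)^\alpha\le\omega n^\alpha/2$ edges. Delete the $\kappa n$ vertices of largest degree, and then repeatedly delete vertices of degree below $\omega n^{\alpha-1}/4$. Finally, keep each edge with probability $8N/\omega$.

By Chernoff's inequality, we obtain a bipartite $H_N$-free graph with at most $n$ vertices and $\Omega(n)$ on each side. Its degrees lie between $d=\lceil Nn^{\alpha-1}\rceil$ and $O(d)$, and every set $U$ spans $O(N|U|^\alpha+|U|\log n)$ edges. We take $n$ so large that $M=\lceil\log n\rceil\ge N|H_N|$.

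Let $G$ and $H$ be the ultraproducts of these graphs and of the graphs $H_N$. Then $N$ is infinite, and $G$ contains no internal copy of $H$. We treat $G$, $N$ and $M$ as constants, and measure dimension in base $d$. A vertex has dimension at most $2+\eps$, and at most $1$ over any of its neighbors. Generic choices attain these bounds.

For every edge $xy$ and all parameters $C$,
\begin{equation}\label{eq:sparse}
\min\{\delta(x/yC),\delta(y/xC)\}\le\tfrac12\min\{\delta(x/C),\delta(y/C)\}.
\end{equation}
Indeed, sets $A,B$ with $|A|\le|B|$ span at most $d^{o(1)}|A|^{1/2}|B|$ edges, as we see by cutting $B$ into parts of size $|A|$. Apply this to an internal set of copies of $xy$ of full dimension.

An internal set of at most $M$ vertices is \textit{small}. We shall often use the following principle.
\begin{quote}
$(*)$ If every vertex of a tuple has positive dimension over $C$, then every $C$-definable set containing the tuple has a member avoiding any given small set.
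\end{quote}
Otherwise the first small set meeting all members would be $C$-definable and would contain a vertex of the tuple.

\subsection{Linking stars}

Let $E$ be an internal bipartite graph whose left and right vertices are tuples of vertices of $G$. Two left tuples, possibly equal, are \textit{linked} if for every small set $Z$ they are joined by a walk of length $L$ in $E$ whose interior tuples are pairwise disjoint and avoid $Z$. A \textit{labeling} $\Lambda$ is an internal family of disjoint \textit{classes} of pairwise linked left tuples, together with an assignment of a class to each right tuple. A left tuple is labeled by the class containing it, if there is one.

A pair $(S,S')$ of tuples is \textit{spread} over $C$ if every vertex of either tuple has dimension at least $\eps/2$ over $C$ and the other tuple. Put $\eta=\eps/1000$.

\begin{lemma}\label{lem:link}
Let $w$ be a tuple containing a pair $(S,S')$ that is spread over $C$, where $S,S'$ have at most five vertices each. There are an internal set $E$ of copies of $(S,S')$ over $C$ and a labeling $\Lambda$ of $E$ such that, after replacing $w$ by a copy over $C$,
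\[
\Lambda(S)=\Lambda(S')\qquad\text{and}\qquad\delta(w/CE\Lambda)\ge\delta(w/C)-\eta .
\]
\end{lemma}

By additivity, every conditional dimension among subtuples of $w$ then drops by at most $\eta$ when $E$ and $\Lambda$ are added to the parameters.

\begin{proof}
We omit $C$. Take $E$ of full dimension, and let $\Delta,\Delta'$ be its maximum left and right degrees. Then $\Delta=d^{\delta(S'/S)+o(1)}$, and at most $d^{-\eps/2+o(1)}\Delta$ neighbors of a left tuple contain any given vertex. The same holds on the right.

We choose classes one at a time. Suppose that the set $V$ of unclassified left tuples still meets half of the edges. Let $B$ be the adjacency matrix from $V$ to the right tuples, and put $P=BB^{\mathsf T}/(\Delta\Delta')$. This matrix is positive semidefinite with row sums at most $1$. By Cauchy--Schwarz, its average row sum is $d^{-o(1)}$. By Jensen's inequality for the spectral measure, the same holds for $P^j$ for each finite $j$. So the largest entry $g_j$ of $P^j$ lies in $[d^{-11},1]$. With $\kappa=d^{-11\eps/C_1}$, there is therefore $j\in\{1,3,9,\dots,L/12\}$ such that $g_{3j}\ge\kappa g$, where $g=g_j$.

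The largest entry of $P^{3j}$ is on the diagonal, so for some $R$,
\[
\sum_{T,T'}P^j(R,T)P^j(T,T')P^j(T',R)\ge\kappa g .
\]
Terms with a factor below $\kappa g/6$ contribute at most $\kappa g/2$. Hence at least $\kappa/(2g^2)$ terms have no such factor, and they involve at most $6/(\kappa g)$ tuples. By Theorem~\ref{thm:paths}, there are sets $U,U'$ of size at least $\kappa^{O(1)}/g$ with $P^{3j}\ge\kappa^{O(1)}g$ on $U\times U'$. Consequently
\begin{equation}\label{eq:kernel}
P^{6j}\ge\kappa^{O(1)}g\ \text{ on }U\times U,\qquad 1_U^{\mathsf T}P1_U\ge1_U^{\mathsf T}P^{6j}1_U\ge\kappa^{O(1)}|U|.
\end{equation}

We show that $U$ can serve as a class. Let $|Z|\le2M$. An entry of $P^{6j}$ is a weighted count of walks of length $12j$. Consider those in which a specified interior tuple meets $Z$, or two specified interior tuples meet. Cut the walk into six blocks of length $2j$, and choose a block with no specified position in its interior. Bound its weight by $g$, and expose the rest of the walk from the two ends. One exposed step must hit a known set of $O(M)$ vertices. So these walks have weight at most $d^{-\eps/2+o(1)}g$, which is negligible compared with \eqref{eq:kernel} when $C_1$ is large.

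Thus any two members of $U$ are joined by a suitable walk of length $12j$. Also, $U$ has a member avoiding $Z$. Indeed, a row of $P^{6j}$ indexed by a member of $U$ gives weight at least $\kappa^{O(1)}$ to $U$, and at most $d^{-\eps/2+o(1)}$ to the tuples meeting $Z$. Since $12j$ divides $L$, we can concatenate walks through new members of $U$ to obtain length $L$.

When the process stops, the classes contain at least $|E|/(2\Delta)$ tuples. Label each right tuple $T'$ by a class $U$ maximizing its number $d_U(T')$ of neighbors in $U$. By \eqref{eq:kernel}, the number of edges whose ends have equal labels is at least
\[
\frac1{\Delta'}\sum_U\sum_{T'}d_U(T')^2\ge\kappa^{O(1)}\Delta\sum_U|U|\ge d^{-\eta}|E|.
\]
Take a generic such edge. Extend it to a copy of $w$ that is independent of $E,\Lambda$ over this edge.
\end{proof}

Let $uxx'v$ be a path with $\delta(x/uv),\delta(x'/uv)>0$. Nine independent copies $x_ix'_i$ of $xx'$ over $uv$ give a step $w=(S,S')$ with centers $u,v$. For $J\subseteq[9]$, additivity gives
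\begin{equation}\label{eq:center}
\delta(v/S_J)\ge\delta(v/u)-|J|\big(1-\delta(x/uv)\big),
\end{equation}
and symmetrically for $\delta(u/S'_J)$. Call the path \textit{usable} if every vertex of $S_J$ has dimension at least $\eps$ over $S'_J$ when $|J|=5$, and every vertex of $S'_I$ has dimension at least $\eps$ over $S_I$ when $|I|=4$.

For a usable path, apply Lemma~\ref{lem:link} to the $126$ pairs $(S_I,S'_I)$ with $|I|=4$ in turn. Add the labelings $\Lambda_I$ to the parameters. All dimensions within $w$ drop by less than $\eps/2$, and the class
\[
\lambda_I(w)=\Lambda_I(S_I)=\Lambda_I(S'_I)
\]
is determined by each of $S_I$ and $S'_I$. By $(*)$, the step $w$ is \textit{sound} in the following sense: for each $5$-set $J$ and each small set $Z$, some $5$-star avoids $Z$, forms a step with $S'_J$, and has the same labels as $S_J$ on its five $4$-substars.

\begin{lemma}\label{lem:embed}
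There is no internal embedding of the core in $G$ together with an internal assignment of classes to wires such that:
\begin{enumerate}
\item[\rm(1)] each port centered at $u$ belongs to the class of its wire;
\item[\rm(2)] for each pendant $y$ at $v$, some sound step has $S'_{1236}=(v;x'_1,x'_2,x'_3,y)$, and its class $\lambda_{1236}$ is assigned to the wire of $y$;
\item[\rm(3)] for each node $\Nd(a,b,s,t)$, there are a sound step and indices $4\le i<j<l\le9$ such that $a,b,s,t$ are assigned its classes $\lambda_{123i},\lambda_{123j},\lambda_{123l},\lambda_{1ijl}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Give the two inner wires of each node the classes $\lambda_{12ij}$ and $\lambda_{12il}$. By soundness, we can greedily embed the remaining ports and the $5$-stars of all nodes so that every star in a wire lies in its class. Then we can greedily embed the connecting sequences of steps. The set of used vertices is always small, so this gives a copy of $H$.
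\end{proof}

Skeletons are found in the same way. Let $C$ contain the frame. A \textit{bridge} over $C$ is a path $uxc\ell yv$ such that $((c,x),(\ell,y))$ is spread over $C$. Apply Lemma~\ref{lem:link} to this pair, let $U$ be its class, and choose a root and its pendant from $U$. Both $(c,x)$ and $(\ell,y)$ determine $U$. So by $(*)$, outside any small set there is a copy of $\ell$ that has neighbors in $U$ avoiding any small set. Taking these as tips and linking three such neighbors to the root, we greedily obtain a skeleton. Its path vertices are copies of $c$ or $\ell$, and its pendants are copies of $x$ or $y$, over $C$. The greedy process may start from any finite partial skeleton with this root.

\subsection{Large codegrees}

\begin{lemma}\label{lem:light}
There is an absolute constant $C_0$ such that, if $\sigma\ge\eps$ and $xyz$ is a path with $\delta(xyz)\ge4-\sigma$, then $\delta(y/xz)\le C_0\sigma$.
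\end{lemma}

\begin{proof}
We may assume that $\sigma\le10^{-3}$. Suppose that the lemma fails. We first find a usable path $uxx'v$. Write
\[
a=\delta(x/uvx'),\qquad b=\delta(x'/uvx).
\]
In the associated step, each leaf of $S$ has dimension at least $a$ over $S'$, and each leaf of $S'$ has dimension at least $b$ over $S$.

\medskip
\noindent\textbf{Case 1.} Some path $uvx'$ of dimension at least $4-\sigma$ has $\delta(v/ux')\ge0.39$.

Let $x$ be an independent copy of $v$ over $ux'$. Then $a\ge0.39$, and each of $\delta(u/v)$, $\delta(v/u)$, $\delta(x'/uv)$ is at least $1-2\sigma$. Since $\delta(x/uv)+b=\delta(x'/uv)+a$, we have $b\ge a-2\sigma$. By \eqref{eq:sparse}, $\delta(x/uv)\ge0.78-4\sigma$. Now \eqref{eq:center} gives $\delta(u/S'_J)\ge1-12\sigma$ for $|J|=5$, and $\delta(v/S_I)\ge0.12-18\sigma$ for $|I|=4$. So the path is usable.

\medskip
\noindent\textbf{Case 2.} There is no such path.

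Take a counterexample $uxx'$ and a generic neighbor $v$ of $x'$. Then $\delta(uxx'v)\ge5-\sigma$, $a>C_0\sigma$, and $a,b<0.39$. With $e=\delta(xx'/uv)$, we have $e\ge1-3\sigma$, $\delta(v/u)\ge3-2\sigma-e$ and $\delta(x/uv)=e-b$. By \eqref{eq:center} and symmetry, for $|J|\le5$,
\begin{equation}\label{eq:five}
\delta(v/S_J)\ge2-5b-14\sigma,\qquad\delta(u/S'_J)\ge2-5a-14\sigma .
\end{equation}
Both bounds exceed $\eps$, so the path is usable if $b\ge\sigma$. If $b<\sigma$, each leaf of $S'_J$ has dimension at least $\delta(v/S_J)-1\ge1-19\sigma$ over $S_J$, and the path is again usable.

\medskip
In either case, label the step $w$ as above. Let $C'=(u,x_1,x_2,x_3,\lambda_{1236})$, and let $C$ consist of $C'$ and $v,x'_1,x'_2,x'_3$.

\begin{claim}
There is a bridge $uxc\ell yv$ over $C$ in which $x$ is a copy of $x_6$ and $y$ is a copy of $x'_6$ over $C$.
\end{claim}

\begin{proof}
If $b\ge\sigma$, then $(x_6,x'_6)$ is spread over $C$. Take $\ell=x_6$ and $c=x'_6$. Let $x$ be an independent copy of $\ell$ over $Cc$, and $y$ an independent copy of $c$ over $C\ell$. This is a bridge.

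Suppose that $b<\sigma$, so we are in Case 2. Take $\ell=x_6$ and $y=x'_6$. Let $c$ be an independent copy of $y$ over $C'\ell$, and $x$ an independent copy of $\ell$ over $Cc$. Put $t=\delta(\ell/C'c)\ge a-\eps$. We have $\delta(C/C')\le2+\eps+3b$, whereas \eqref{eq:five} gives
\[
\delta(C/C'\ell c)=\delta(C/C'\ell)\ge\delta(v/S_{1236})\ge2-O(\sigma).
\]
Hence $I(\ell;C/C'c)=O(\sigma)$ and $\delta(\ell/Cc)\ge t-O(\sigma)$. This bounds both $\delta(\ell/Ccx)$ and $\delta(x/C\ell y)$ from below.

Next, $\delta(c/C\ell y)=\delta(y/C'c\ell)=\delta(y/C'\ell)\ge1-O(\sigma)$. Applying \eqref{eq:sparse} to $\ell y$ over $C'c$ therefore gives $\delta(\ell/C'cy)\le t/2$. Thus
\[
\delta(y/Ccx)=\delta(y/Cc)\ge\delta(\ell/Cc)-\delta(\ell/Ccy)\ge t/2-O(\sigma).
\]
For large $C_0$, all four dimensions are at least $\eps$.
\end{proof}

Use the first three strands of $w$ as the frame, and build a skeleton from this bridge. For $4\le i\le9$, the vertex $x_i$ has dimension at least $a-\eps>0$ over the frame and $\lambda_{123i}$, because $S'$ determines this class. By $(*)$ we can complete the core so that the ports of color $i$ at $u$ lie in $\lambda_{123i}$, and those of $z,z'$ lie in $\lambda_{1238}$. Use $w$ for every node, with indices $(4,5,6)$ in the tests and $(i,7,8)$ in a switch at a vertex of color $i$. This assigns classes consistently and contradicts Lemma~\ref{lem:embed}.
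\end{proof}

\section{Recovering the field}\label{sec:field}

For dimensions, $\approx$, $\lesssim$ and $\gtrsim$ allow an error $O(\eps)$. For cardinalities, $\lesssim$ and $\gtrsim$ allow a factor $d^{O(\eps)}$. All these implied constants are absolute. We say that $b$ \textit{nearly determines} $a$ if $\delta(a/b)\approx0$. By Lemma~\ref{lem:light}, the ends of a three-vertex path of dimension $\approx4$ nearly determine its middle.

Take a generic path $uxx'v$. Here $a\approx b\approx0$, so $\delta(uv)\approx4$ and $\delta(x/uv)\approx\delta(x'/uv)\approx1$. The computation of \eqref{eq:five} gives $\delta(v/S_J)\approx\delta(u/S'_J)\approx2$ for $|J|\le5$. So the path is usable. Let $w=(S,S')$ be the resulting labeled step.

\begin{lemma}\label{lem:label}
Let $I$ be a $4$-set containing distinct indices $i,j,l$. Then $\delta(\lambda_I)\lesssim1$ and $I(\lambda_I;ux_ix_jx_l)\approx0$.
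\end{lemma}

\begin{proof}
Write $S,S',\lambda$ for $S_I,S'_I,\lambda_I$. Let $\tilde S$ be an independent copy of $S$ over $S'x_i$. It also has label $\lambda$. We have $\delta(u/S'x_i)\gtrsim2-1$, and $x_ix_j$ nearly determines $u$. Hence $\delta(\tilde u/SS')\approx\delta(\tilde x_j/SS')\approx1$.

The path $x_jx'_j\tilde x_j$ thus has dimension $\approx4$, so its ends nearly determine $x'_j$. The same holds for $l$, and $x'_jx'_l$ nearly determines $v$. Therefore
\[
\delta(\tilde x_j/S)\gtrsim\delta(x'_j\tilde x_j/S)\approx2,\qquad
\delta(\tilde u\tilde x_j\tilde x_l/S)\gtrsim\delta(v\tilde u/S)\approx3 .
\]
So $\delta(x_j/\lambda)\gtrsim2$ and $\delta(ux_jx_l/x_i\lambda)\gtrsim3$. The first bound holds for $x_i$ by the same argument. Thus $\delta(ux_ix_jx_l/\lambda)\gtrsim5$. Both assertions follow, since $\delta(ux_ix_jx_l)\lesssim5$ and $\delta(S)\lesssim6$.
\end{proof}

We now fix the data needed to operate the switches. Let $w^-$ be $w$ without strand $7$. For $i\in\{4,5,6\}$ and $j\in\{8,9\}$, replace strand $7$ by an independent copy over $w^-$, and let $\tau_{ij}$ be the class $\lambda_{1i7j}$ of the resulting sound step. With $D=(u,x_1,x_i,x_j)$, Lemma~\ref{lem:label} gives
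\[
I(\tau_{ij};w^-)\le I(\tau_{ij};D)+I(x_7;w^-/D)\approx0 .
\]
The six classes are independent over $w^-$, so together they also have mutual information $\approx0$ with $w^-$. Let $C$ consist of $u,v$, the strands $1,2,3,8,9$ and these six classes. Then $\delta(x_4x_5x_6/C)\approx3$.

Take an internal set $\cR$ of copies of $(x_4,x_5,x_6)$ over $C$ of full dimension. Using a random partition of the vertices, we may assume that its projections $X_4,X_5,X_6\subseteq N(u)$ are disjoint. Call a sound step \textit{based} if it shares $u,v$ and the strands $1,2,3,8,9$ with $w$. Then:
\begin{enumerate}
\item[(R1)] Every triple in $\cR$ extends to a based step. Its \textit{label} $\lambda_{1456}$ takes $\lesssim d$ values, and $|\cR|\gtrsim d^3$.
\item[(R2)] For $x\in X_i$ and $j\in\{8,9\}$, some based step has $x_i=x$ and $\lambda_{1i7j}=\tau_{ij}$.
\end{enumerate}
For each $x\in X_6$, choose internally a vertex $x'$ such that $xx'$ is strand $6$ of a based step.

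\begin{lemma}\label{lem:bridge}
Let $Y\subseteq X_6$ be internal with $|Y|\gtrsim d$. Let $C'$ contain $C$, $Y$ and the map $x\mapsto x'$. There is a bridge $uxc\ell yv$ over $C'$ with $x\in Y$ and $y=\tilde x'$ for some $\tilde x\in Y$. Moreover, each vertex of $(c,x)$ or $(\ell,y)$ has dimension $\approx1$ over $C'$ and the other pair.
\end{lemma}

\begin{proof}
Take independent generic $x,\tilde x\in Y$ over $C'$, and put $y=\tilde x'$. Since $\delta(uvx\tilde x)\approx6$ and $v\in N(y)$, the path $xu\tilde xy$ has dimension $\approx5$. So $uy$ nearly determines $\tilde x$, and $\delta(xy/C')\approx2$. Also $\delta(u\tilde x/xy)\gtrsim1$.

Let $(c,\ell)$ be an independent copy of $(u,\tilde x)$ over $xy$. Then $x\ell$ nearly determines $c$, and $cy$ nearly determines $\ell$. So each of $c,\ell$ has dimension $\approx1$ over $C'xy$. The paths $uxc$ and $vy\ell$ therefore have dimension $\approx4$, so $uc$ nearly determines $x$, and $v\ell$ nearly determines $y$.

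Finally, $\delta(xc\ell y/C')\gtrsim3$ and $\delta(xc/C')\le2$, so $\delta(\ell y/C'cx)\gtrsim1$. Over $C'cx$, each of $\ell,y$ nearly determines the other, so both have dimension $\approx1$. The other direction is symmetric.
\end{proof}

By \eqref{eq:sparse}, this bridge has $\delta(c/C')\approx\delta(\ell/C')\approx2$. In particular, the paths of the resulting skeletons avoid $N(u)$.

Call a skeleton on the frame of $w$ \textit{admissible} if it avoids $x_8,x_9$, its paths avoid $N(u)$, and each pendant is internally \textit{associated} with some $x\in X_6$, being equal to $x$ at $u$ or to $x'$ at $v$. By Lemma~\ref{lem:bridge} with $Y=X_6$, admissible skeletons exist.

\begin{definition}
A \textit{chart} is an injection $\iota$ of $X_4\cup X_5\cup X_6$ into a field such that, for $(a,b,s)\in\cR$, the quotient $(\iota s-\iota a)/(\iota b-\iota a)$ depends only on the label of $(a,b,s)$. It need not be internal.
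\end{definition}

\begin{lemma}\label{lem:chart}
For every admissible skeleton, there are a limit model, a chart $\iota$ into its field, and an embedding of the frame and skeleton in its graph, such that every pendant associated with $x$ has value $\iota x$.
\end{lemma}

\begin{proof}
Let $\cR_0\subseteq\cR$ be finite. Complete the skeleton to a core with $z=x_8$ and $z'=x_9$. Choose the further neighbors of color $i$ from $X_i$, so that every vertex occurring in $\cR_0$ is a colored neighbor of $u$. Associate these further neighbors with themselves.

Form a test with one variable for each vertex and each label occurring in $\cR_0$, and one quadruple for each triple and its label. Assign to the variable of $x$ all colored vertices associated with $x$.

Suppose that this is one of the unsatisfiable tests, say $T_j$. For $x\in X_i$, let $[x]=\Lambda_{123i}(u;x_1,x_2,x_3,x)$. Assign classes to wires as follows.
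\begin{itemize}
\item A colored vertex associated with $x$ gets $[x]$.
\item The wires $z_0,\dots,z_{j-1}$ get $\lambda_{1238}(w)$, and $z_j,\dots,z_g$ get $\lambda_{1239}(w)$.
\item In $T_j$, the variable of $x$ gets $[x]$ and the variable of a label gets that label. Its nodes use the steps from (R1). In every other test, all variables and nodes use one fixed triple of $\cR$ in the same way.
\item A switch of $T_j$ joins two wires of the same class $[x]$, with $x\in X_i$. Its nodes use one based step with $x_i=x$, with indices $(i,7,8)$ and $(i,7,9)$.
\item Any other switch joins wires of classes $[x]$ and $[\tilde x]$ with $x,\tilde x\in X_i$. Its two controls have the same class $\lambda_{123l}(w)$, where $l\in\{8,9\}$. Its first two nodes use the step from (R2) for $x$, and its last two use that for $\tilde x$, all with indices $(i,7,l)$. Both $t$ and $t'$ get $\tau_{il}$.
\end{itemize}
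This contradicts Lemma~\ref{lem:embed}.

So the test is satisfiable, in an ultraproduct of models. The variables of distinct vertices have distinct values, because these vertices are distinct neighbors of $u$ in the core. Now take an ultraproduct over all $\cR_0$, using an ultrafilter which contains $\{\cR_0:t\in\cR_0\}$ for every $t\in\cR$.
\end{proof}

In particular, charts exist. Although they are external, they force an internal field.

\begin{lemma}\label{lem:field}
There are an internal field $K$ with $|K|\lesssim d$, an internal set $Y\subseteq X_6$ with $|Y|\gtrsim d$, and an internal injection $\xi:Y\to K$ with the following property. For every chart $\iota$ into a field $F$, there are an embedding $\jmath:K\to F$ and a M\"obius map $\mu$ over $F$ such that $\iota=\mu\circ\jmath\circ\xi$ on $Y$.
\end{lemma}

\begin{proof}
We omit $\iota$ from formulas. A \textit{family} is an expression, indexed by an internal set, which has a value in each chart. It is \textit{large} if it has $\gtrsim d$ indices and is injective in every chart. It is \textit{thin} if its indices have an internal partition into $\lesssim d$ parts, on each of which it is constant in every chart. Sums and differences of families are indexed by pairs. Write $U\sim V$ if $U-V$ is thin. This relation is symmetric, and is preserved by passing to subfamilies and by multiplying both sides by a scalar.

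We prove thinness by counting witnesses. Suppose that each index has at least $t$ witnesses in an internal set $W$, and that indices with a common witness have equal values in every chart. A maximal set of indices with disjoint witness sets then gives a suitable partition into at most $|W|/t$ parts. Every partition below is produced from $\cR$ and its labels by such finite procedures, with uniform bounds. So it depends internally on any parameters, and does not depend on a chart.

\begin{claim}\label{cl:ruzsa}
Let $B$ be large and $U\sim B\sim V$. Then $U\sim V$. If also $B\sim B$, then $U\pm V\sim B$.
\end{claim}

\begin{proof}
Write $\langle a-b\rangle$ for the part containing the pair $(a,b)$. The pairs $(\langle a-b\rangle,\langle b-a'\rangle)$ with $b\in B$ give $|B|$ distinct witnesses for $a-a'\in U-V$, out of $\lesssim d^2$. This proves the first assertion.

For $a\in U$, the set $\{\langle a-b\rangle:b\in B\}$ has density $\rho\gtrsim1$ among all parts. By Cauchy--Schwarz, a maximal collection of these sets with pairwise intersections of density below $\rho^2/2$ has at most $2/\rho$ members. So there are $\lesssim1$ representatives such that each $a\in U$ has a representative $a_0$ and $\gtrsim d$ expressions $a=a_0+b_1-b_2$. Likewise, each $a'\in\pm V$ has $\gtrsim d$ expressions $a'=a'_0+b_3-b_4$. Then
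\[
(a_0,\ a'_0,\ \langle b_1-b\rangle,\ \langle b_3-b_2\rangle,\ b_4)
\]
determines $a+a'-b$. For fixed $a,a',b$, it also determines $b_1$ and $b_4$. This gives $\gtrsim d^2$ witnesses out of $\lesssim d^3$.
\end{proof}

By (R1), at least half of the triples have a label shared by $\gtrsim d^2$ triples. Fix $a_0,b_0$ such that $(a_0,b_0,s)$ is such a triple for $\gtrsim d$ vertices $s$. Put $\rho_s=(s-a_0)/(s-b_0)$. These values are distinct and differ from $0$ and $1$. Each triple $(a,b,s_1)$ with the same label as $(a_0,b_0,s)$ satisfies
\[
a-\rho_sb=(1-\rho_s)s_1 .
\]
In particular, any two of its entries determine the third. Apply Theorem~\ref{thm:paths} to the $\gtrsim d^2$ pairs $(a,b)$ arising in this way. We obtain large sets $A_s\subseteq X_4$ and $B_s\subseteq X_5$ such that each element of $A_s-\rho_sB_s$ has $\gtrsim d^2$ expressions $(1-\rho_s)(s_1-s_2+s_3)$. Hence $A_s\sim\rho_sB_s$.

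By Cauchy--Schwarz, there are $s_0$ and a set $Y$ of $\gtrsim d$ vertices $s$ for which $A_s\cap A_{s_0}$ and $B_s\cap B_{s_0}$ are both large. Put $B=B_{s_0}$ and $\kappa_s=\rho_s/\rho_{s_0}$. Claim~\ref{cl:ruzsa} gives $B\sim B$, and for $s\in Y$,
\[
\rho_sB\sim\rho_s(B_s\cap B)\sim A_s\cap A_{s_0}\sim\rho_{s_0}B .
\]
Call a scalar $\kappa$ \textit{good} if $\kappa B\sim B$. Thus every $\kappa_s$ is good, and so is $0$. By Claim~\ref{cl:ruzsa}, sums and differences of good scalars are good. If $\kappa,\kappa'$ are good and $\kappa$ is nonzero in every chart, then $\kappa^{-1}$ is good, and so is $\kappa\kappa'$ because $\kappa\kappa'B\sim\kappa B\sim B$. We apply these rules only a bounded number of times.

A uniformly good family of scalars is thin. Indeed, for good $\kappa$, Cauchy--Schwarz gives $\gtrsim d^3$ quadruples in $B^4$ with $\langle\kappa b_1-b_2\rangle=\langle\kappa b_3-b_4\rangle$ and $b_1\ne b_3$. Each of them determines $\kappa$.

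A \textit{quotient} is an expression $(\kappa_{s_1}-\kappa_{s_2})/(\kappa_{s_3}-\kappa_{s_4})$ with $s_i\in Y$ and $s_3\ne s_4$. In any chart, it vanishes exactly when $s_1=s_2$. Let $\zeta$ be some $\kappa_s$, or the sum, difference or product of two quotients. The family $\kappa_s+\zeta\kappa_{s'}$, indexed by $Y^2$, is uniformly good and hence thin. Since $|Y|^2\gtrsim d^2$, two indices lie in the same part. This expresses $\zeta$ as a quotient, chosen internally and valid in every chart.

So we have internal operations of addition, subtraction and multiplication on quotients. Two quotients have equal values exactly when the quotient chosen for their difference has $s_1=s_2$. Thus equality is internal and independent of the chart. The quotients modulo equality form an internal field $K$, which every chart embeds in its field. We have $|K|\lesssim d$ because the family of quotients is thin. Let $\xi(s)$ be the element representing $\kappa_s$. As $\kappa_s$ is a M\"obius function of $s$, the lemma follows.
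\end{proof}

It remains to remove the errors $O(\eps)$. We do this by giving coordinates to at least half of the neighbors of many vertices.

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:main}}]
By Lemmas~\ref{lem:trans} and~\ref{lem:lower}, it suffices to derive a contradiction from the assumption made in Section~\ref{sec:embed}.

Take $K,Y,\xi$ from Lemma~\ref{lem:field}, and put $q=|K|$. Apply Lemma~\ref{lem:link} to the bridge that Lemma~\ref{lem:bridge} gives for $Y$, obtaining a graph $E$ and a class $U$. By \eqref{eq:sparse} over $U$, the first entries of the pairs in $U$ form a set of dimension $\approx2$. Fix a root pair in $U$, and discard the $O(d)$ pairs meeting it. Let $\cC$ be the set of remaining first entries, and choose a pair $(c,x(c))$ for each $c\in\cC$. Associate each possible pendant $y$ at $v$ with some $x\in Y$ satisfying $x'=y$, and put $\xi(y)=\xi(x)$.

An \textit{arm} is a walk of length $L$ in $E$, through pairwise disjoint pairs, from the root pair to some $(c,x(c))$. Let $t_0,\dots,t_L$ be the values of $\xi$ on its pendants. Consecutive values differ, since $y\ne x'$ in a bridge. The \textit{line} of the arm is the line in $K^2$ with slope $t_L$ and intercept
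\[
\prod_{i\text{ odd}}\frac{t_i-t_{i+1}}{t_i-t_{i-1}} .
\]
The arm \textit{reaches} every neighbor of $c$ that it does not contain. Call a vertex $\ell\notin N(u)\cup\{v\}$ \textit{rich} if, for every small set $Z$, it has a neighbor $c\in\cC$ with $c,x(c)\notin Z$. A rich vertex is reached by arms avoiding any given finite set, apart from the root pair. We ignore the root pair when calling arms disjoint.

\begin{claim}\label{cl:points}
There is an internal injection $\pi$ from the rich vertices to $K^2$ such that $\pi(\ell)$ lies on the line of every arm reaching $\ell$. Its image $P$ satisfies $|P|=O(q^\beta)$.
\end{claim}

\begin{proof}
Take finitely many rich vertices and three arms reaching each, all disjoint from one another and from these vertices. Extend them to an admissible skeleton and apply Lemma~\ref{lem:chart}. Regard the side of $v$ in the limit model as the point set $\cP$. Make $u$ the line at infinity and $v$ the origin. By Lemma~\ref{lem:field}, we can embed $K$ in $F$ and choose linear coordinates in which the slope of every pendant is its value under $\xi$.

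No point on the paths of the skeleton is at infinity, since it would equal the pendant of an adjacent line. Likewise no line on these paths passes through the origin. Scale so that the root has intercept $1$. A line of slope $t_{i-1}$ and intercept $e$ meets the line of slope $t_i$ through the origin at first coordinate $e/(t_i-t_{i-1})$. The line of slope $t_{i+1}$ through this point has intercept $e(t_i-t_{i+1})/(t_i-t_{i-1})$. So the last path vertex of each chosen arm is mapped to the line of that arm.

Thus the lines of three disjoint arms reaching $\ell$ are concurrent, and they have distinct slopes. Let $\pi(\ell)$ be the intersection of the lines of two disjoint arms reaching $\ell$. Given any other arm reaching $\ell$, take two more arms disjoint from all three and from each other. Concurrency shows that its line also contains $\pi(\ell)$.

In the embedding above, each chosen $\ell$ is mapped to $\pi(\ell)$. So $\pi$ is injective. Also, for each finite subset of $P$, there are an embedding of $K$ in a limit model and a projective map taking this subset into $\cP$. An ultraproduct over the finite subsets gives the same for all of $P$. Now apply Lemma~\ref{lem:rigid}.
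\end{proof}

Fix one arm for each $c\in\cC$, and let $\lambda(c)$ be its line. Add all these internal objects to the parameters. Let $c\in\cC$ be generic, and let $\ell$ be a generic neighbor of $c$. Then $\delta(c/\ell)\approx1$, and \eqref{eq:sparse} gives $\delta(\ell)\approx2$. Applied over $x(c)$, it gives $\delta(c/\ell x(c))\le1/2$. Hence
\begin{equation}\label{eq:rich}
\delta(x(c)/\ell)\gtrsim1/2,
\end{equation}
and $\ell$ is rich by $(*)$. The edges from $\cC$ to vertices that are not rich therefore form a set of dimension less than $\delta(\cC)+1$. So the set $\cC'$ of vertices in $\cC$ at least half of whose neighbors are rich has $|\cC'|\ge|\cC|/2$. By Claim~\ref{cl:points}, every line in $\cL=\lambda(\cC')$ contains at least $d/3$ points of $P$.

Now take $c$ generic in $\cC'$, a generic neighbor $\ell$, and an independent copy $\tilde c$ of $c$ over $\ell$. By \eqref{eq:rich}, the lines $\lambda(c)$ and $\lambda(\tilde c)$ have different slopes. They meet in $\pi(\ell)$. Over $c$, the line $\lambda(\tilde c)$ therefore determines both $\ell$ and $x(\tilde c)$. This gives $\delta(\cL)\gtrsim3/2$.

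By Theorem~\ref{thm:vinh},
\[
\frac d3\le\frac{|P|}q+\sqrt{\frac{q|P|}{|\cL|}}\le\frac{|P|}q+d^{3/4+O(\eps)} .
\]
Since $|P|=O(q^\beta)$ and $|P|\le n$, it follows that
\[
d=O(|P|/q)=O(|P|^{1-1/\beta})=O(n^{\alpha-1}).
\]
But $d\ge Nn^{\alpha-1}$ with $N$ infinite, a contradiction. Hence $\ex(n,H_N)=O(n^\alpha)$ for some finite $N$, and this graph $H_N$ proves the theorem.
\end{proof}

\section{Concluding remarks}

The exponent in Theorem~\ref{thm:main} is explicit, but the compactness argument gives no bound on the order of $H$. We have also not determined the factor $n^{o(1)}$. In particular, we do not claim that $\ex(n,H)=\Theta(n^\alpha)$ for an irrational $\alpha$. The following weak form of Conjecture~\ref{conj} is not affected by our result.

\begin{problem}
Does $\log\ex(n,H)/\log n$ converge for every bipartite graph $H$ with at least two edges?
\end{problem}

In view of \cite{AS,GWX}, it is also natural to count triangles.

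\begin{problem}
Is there a graph $H$ with $\ex(n,K_3,H)=n^{\alpha+o(1)}$ for an irrational $\alpha$?
\end{problem}

\end{document}
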